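\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\Bbbk}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\fe}{\mathfrak e}
\newcommand{\one}{\mathbf 1}
\newcommand{\tb}{\mathbf t}
\newcommand{\ep}{\varepsilon}
\newcommand{\rKh}{\widetilde{Kh}}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sH}{\mathsf H}
\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
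\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[A summand of mutants of ribbon knots]{An infinite rank summand of mutants of ribbon knots via Khovanov homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the smooth knot concordance group has a direct summand $\Z^\infty$ with a basis of Conway mutants of ribbon knots. These knots have unknotting number one and trivial Alexander polynomial, so they are topologically slice.

The proof has two parts. First, we take the monodromy filtration of Sano's operator $e$ on reduced Khovanov homology and reduce it modulo a prime. This gives an integer valued concordance homomorphism for each odd prime, and another in characteristic zero. Second, we evaluate these homomorphisms by hand on an infinite family of knots. A clasp is the cone of a central element of Bar-Natan's category, and this turns the computation into linear algebra over $\mathfrak{sl}_2$.
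\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $T(a,b)$ be the pretzel tangle with two columns of $a$ and $b$ half twists. We multiply four-ended tangles by stacking them from top to bottom. The \emph{clasp closure} of a tangle joins its two top ends by one arc and its two bottom ends by another, with a clasp of two negative crossings between the arcs (Figure \ref{fig}). For $m\geq 1$ we study the following knots.
\begin{center}
\begin{tabular}{c|c}
\textbf{Knot} & \textbf{Clasp closure of}\\ \hline
$K_m^\circ$ & $T(4,-3)^m\,T(-4,3)^m$\\ \hline
$K_m$ & $T(4,-3)^m\,T(3,-4)^m$
\end{tabular}
\end{center}
In these knots the two strands of each column are parallel, and the sign of a column is the sign of its crossings.

\begin{figure}[h]
\begin{tikzpicture}[thick]
\draw (0,0) rectangle (0.9,1.2); \node at (0.45,0.6) {$a$};
\draw (1.5,0) rectangle (2.4,1.2); \node at (1.95,0.6) {$b$};
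\draw (0.2,1.2)--(0.2,1.9) (2.2,1.2)--(2.2,1.9) (0.2,0)--(0.2,-0.7) (2.2,0)--(2.2,-0.7);
\draw (0.7,1.2) to[out=90,in=90] (1.7,1.2);
\draw (0.7,0) to[out=-90,in=-90] (1.7,0);
\draw (5,0) rectangle (6.2,1.2); \node at (5.6,0.6) {$M$};
\draw (7.2,0) rectangle (8.4,1.2); \node at (7.8,0.6) {clasp};
\draw (6,1.2) to[out=90,in=90] (7.4,1.2);
\draw (5.2,1.2) to[out=90,in=90] (8.2,1.2);
\draw (6,0) to[out=-90,in=-90] (7.4,0);
\draw (5.2,0) to[out=-90,in=-90] (8.2,0);
\end{tikzpicture}
\caption{The tangle $T(a,b)$ and the clasp closure of a tangle $M$}
\label{fig}
\end{figure}

If $|a+b|=1$, capping off the top of $T(a,b)$ leaves an unknotted arc. Hence changing one crossing of the clasp unknots both knots. It also follows that $K_m^\circ$ is a symmetric union of the unknot with an even twist, so it is ribbon and has trivial Alexander polynomial \cite{KT,Lamm}.

\begin{defn}
Two knots are \emph{Conway mutants} if one is obtained from the other by rotating a four-ended subtangle through the angle $\pi$.
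\end{defn}

Rotating $T(-4,3)^m$ about its vertical axis turns $K_m^\circ$ into $K_m$. Mutation preserves the Alexander polynomial, so $K_m$ is topologically slice \cite{FQ}.

Problem 1.53 of Kirby's list \cite{Kirby} asks whether mutation preserves the class of a knot in the smooth concordance group $\cC$. It does not. We consider the following sharper form of the problem.

\begin{question}\label{q}
Does $\cC$ have a free direct summand of infinite rank that is generated by mutants of slice knots?
\end{question}

Obstructions to sliceness are not enough for this, even if they prove linear independence. One needs infinitely many homomorphisms from the whole of $\cC$ to $\Z$ that remain independent on mutants of slice knots.

\subsection{Related works}
Kearton \cite{Kea} observed that mutation can change the concordance class. Kirk and Livingston \cite{KL} used Casson--Gordon invariants to show the same for positive mutation. These methods are topological and vanish on knots with trivial Alexander polynomial. Piccirillo \cite{Pic} proved that the Conway knot is not slice by applying Rasmussen's invariant to another knot with the same trace. Rasmussen's invariant itself is unchanged by mutation \cite{KWZ}. Golla and Pinz\'on-Caicedo \cite{GP} proved that the generalized Conway knots $C_{2,n}$ have infinite order, and conjectured the same for all $C_{r,n}$.

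Infinite rank summands generated by topologically slice knots were found with knot Floer homology by Ozsv\'ath--Stipsicz--Szab\'o \cite{OSS} and Dai--Hom--Stoffregen--Truong \cite{DHST}. Kim and Park \cite{KP} found one generated by knots with trivial Alexander polynomial. These works do not address mutation.

The closest work is due to Sano. Following Gorsky--Hogancamp--Mellit \cite{GHM}, he defined an operator $e$ on Khovanov homology that is sensitive to mutation \cite{San1}. He then proved that it commutes with the maps induced by concordances, and showed by computer that $29$ knots of previously unknown status are not slice \cite{San2}. Among them is $C_{3,1}$, which is our $K_1$ up to mirror image. We rely on his operator and on his theorem about concordances, but not on his computations.

\subsection{Main results}
We answer Question \ref{q} in the affirmative.

\begin{thm}\label{thm:main}
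The knots $K_{(p-1)/2}$, where $p$ runs over the odd primes, form a basis of a direct summand $\Z^\infty$ of $\cC$. Each of them is a Conway mutant of a ribbon knot, has trivial Alexander polynomial, and has unknotting number one.
\end{thm}

The theorem follows from the two statements below.

\subsection{Homomorphisms from the monodromy filtration}
Rational reduced Khovanov homology has three structures that respect concordances and connected sums. These are its integral lattice, the subquotient line that survives to Lee homology, and the monodromy filtration of the nilpotent operator $e$. We record the filtration level of the line, both over $\Q$ and after reduction modulo $p$.

\begin{thm}\label{thm:hom}
There are homomorphisms $\fe_p:\cC\to\Z$, for $p=0$ and for each odd prime $p$, given by Definition \ref{def:ep}. For each knot $K$, we have $\fe_p(K)=\fe_0(K)$ for all but finitely many $p$.
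\end{thm}

\subsection{The clasp as a cone}
Let $z$ be the difference of the dots at the two top ends of a tangle. It is central in Bar-Natan's category. Up to a copy of the unknot complex, the complex of $K_m$ is the cone of $z$ on a morphism complex between two tangles. We apply the Cooper--Krushkal projector \cite{CK} to this cone. Stacking of tangles then becomes a tensor product over $\kk[u,\zeta]/(\zeta^2)$, and mutation changes one sign. Everything reduces to a module of rank five in which $2m+1$ appears as a coefficient.

\begin{thm}\label{thm:values}
Let $p$ be zero or a prime with $p\geq 2m+1$. Then
\[
\fe_p(K_m)=\begin{cases}2&\text{if } p=2m+1,\\ 1&\text{otherwise.}\end{cases}
\]
\end{thm}

\subsection{Organization of the paper}
Section \ref{sec:hom} constructs the homomorphisms. Section \ref{sec:tangle} gives a small model for the complex of $K_m$ with its operator. Section \ref{sec:block} treats the single tangle $T(4,-3)$. Section \ref{sec:product} passes to products and proves Theorems \ref{thm:values} and \ref{thm:main}.

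\section{Concordance homomorphisms from the operator $e$}\label{sec:hom}

\subsection{The operator}
Let $\kk$ be $\Z[1/2]$ or one of its localizations. We use the Frobenius algebra $A=\kk[X]$ over $\kk[X^2]$, with $\Delta(1)=X\otimes1+1\otimes X$. The Khovanov complex $C(K)$ of a based oriented knot diagram is a complex of free $A$-modules, where $X$ acts by the dot at the basepoint. The reduced homology is $\rKh(K)=H(C(K)/X)$. We normalize the quantum grading as a \emph{weight}: a dot has weight $1$, a saddle has weight $1/2$, and objects are shifted so that $d$ has weight $0$. ``Degree'' means homological degree, and brackets are graded commutators.

For a crossing $c$, let $\chi_c$ be the reverse saddle at $c$, with the Koszul sign. These operators have degree $-1$. They anticommute, square to zero, and commute with dots. If $X'$ and $X''$ are the dots on the two sides of $c$ along either strand, then
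\[
[d,\chi_c]=X'+X'',\qquad (X'-X'')\chi_c=0.
\]
Travel along the knot from the basepoint. Let $c(j)$ be the $j$-th crossing met. Let $\hat X_j$ be $(-1)^j$ times the dot just after it, with $\hat X_0=X$. Put $\xi_j=(-1)^{j-1}\chi_{c(j)}$. Then
\begin{equation}\label{eq:xi}
[d,\xi_j]=\hat X_{j-1}-\hat X_j,\qquad (\hat X_{j-1}+\hat X_j)\xi_j=0.
\end{equation}
For an arc $\gamma$ of the knot, summing \eqref{eq:xi} over the indices on $\gamma$ gives
\begin{equation}\label{eq:arc}
\Big[d,\sum_j\xi_j\Big]=\hat X_{\rm in}-\hat X_{\rm out},\qquad
\Big[d,\sum_{i<j}\xi_i\xi_j\Big]=(\hat X_{\rm in}+\hat X_{\rm out})\sum_j\xi_j .
\end{equation}
Each crossing is met once at an even time and once at an odd time, so $\sum\xi_j=0$ over the whole knot. Therefore
\[
e=\frac12\sum_{i<j}\xi_i\xi_j
\]
is an $A$-linear chain map of degree $-2$. It does not depend on the basepoint. Up to a constant unit of $\kk$, it is the operator of \cite{San1}. For a connected sum at the basepoint, we have $C(K\#K')=C(K)\otimes_AC(K')$ and $e=e\otimes1+1\otimes e$.

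\begin{thm}[{\cite[Theorem 1]{San2}}, equivariant version]\label{thm:sano}
The map $H(C(K))\to H(C(K'))$ induced by a smooth concordance commutes with $e$.
\end{thm}

We may take a concordance to be a product near the basepoint. It then induces a homogeneous $A$-linear chain map $F$. By the arguments of Lee and Rasmussen \cite{Lee,Ras}, which only need $2$ and $X$ to be invertible, $X^{-1}H(C(K))\cong\kk[X^{\pm1}]$ and $F$ induces an isomorphism on this module.

\begin{cor}\label{cor:red}
The map $F:\rKh(K)\to\rKh(K')$ commutes with $e$.
\end{cor}

\begin{proof}
The complex of the negative trefoil $J$ is equivalent to $A\oplus\Cone(X)$, with $A$ in degree $0$ and the cone in degrees $-3,-2$. Its operator $e$ vanishes on the cone for degree reasons. So $\rKh(K)=H(C(K)\otimes_A\Cone(X))$ embeds in $H(C(K\#J))$, compatibly with $e$. Apply Theorem \ref{thm:sano} to the concordance from $K\#J$ to $K'\#J$, whose map is $F\otimes1$.
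\end{proof}

\subsection{The homomorphisms}
Take $\kk=\Z[1/2]$. Let $V=\rKh(K)\otimes\Q$ and let $\Lambda\subset V$ be the image of $\rKh(K)$. Let $Z\subset V$ be the image of $H(C(K))\otimes\Q$, and let $B\subset Z$ be the image of its $X$-torsion. Over $\Q$, the complex $C(K)$ is equivalent to the sum of one copy of $\Q[X]$ and cones of positive powers of $X$. Hence $\dim Z/B=1$. The same decomposition shows that the annihilator $B^\perp$ consists of the reductions of $\Q[X]$-linear cocycles $C(K)\otimes\Q\to\Q[X]$.

The monodromy filtration of $e$ on $V$ is
\[
W_j=\sum_{a-b=j,\ a,b\geq0}\ker e^{a+1}\cap\operatorname{im}e^b .
\]
In a Jordan block $v,ev,\dots,e^kv$, the vector $e^iv$ has level $k-2i$. Every linear map that commutes with $e$ preserves this filtration. In characteristic zero, the filtration of $e\otimes1+1\otimes e$ is the tensor product filtration \cite[1.6.9]{Del}.

For a subspace $S\subset V$ and an odd prime $p$, let $S_p$ be the image of $S\cap\Lambda$ in $\Lambda/p\Lambda$. Put $S_0=S$. This operation preserves dimensions, inclusions, tensor products and annihilators. It need not preserve intersections.

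\begin{defn}\label{def:ep}
For $p$ zero or an odd prime, we set
\[
\fe_p(K)=\min\{\,j\mid (W_j)_p\cap Z_p\not\subset B_p\,\}.
\]
\end{defn}

A \emph{witness of level $j$} is a vector $v\in(W_j)_p\cap Z_p$ together with a functional $\ell$ on $V_p$ that vanishes on $(W_{j-1})_p+B_p$ and satisfies $\ell(v)\neq0$.

\begin{lemma}\label{lem:witness}
A witness of level $j$ exists if and only if $j=\fe_p(K)$.
\end{lemma}

\begin{proof}
Let $j=\fe_p(K)$, and choose $v\in(W_j)_p\cap Z_p$ outside $B_p$. By minimality, $v\notin(W_{j-1})_p+B_p$, so $\ell$ exists. Conversely, given a witness, $v$ shows that $\fe_p(K)\le j$. The kernel of $\ell$ on $Z_p$ is exactly $B_p$, so $(W_{j-1})_p\cap Z_p\subset B_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
A concordance and its reverse give maps $F$ and $F'$ in the two directions. They preserve $\Lambda$, $Z$ and $B$, and by Corollary \ref{cor:red} they preserve $W_\bullet$. The composite $F'F$ is a homogeneous automorphism of $\kk[X^{\pm1}]$ of weight zero. So it acts on $Z/B$ by a unit of $\kk$, and both maps are isomorphisms on $Z_p/B_p$. This gives inequalities between $\fe_p(K)$ and $\fe_p(K')$ in both directions. Thus $\fe_p$ is a concordance invariant, and in particular it does not depend on the diagram.

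For $K''=K\#K'$, the K\"unneth formula gives $\Lambda''=\Lambda\otimes\Lambda'$. Tensoring cycles and cocycles gives $Z\otimes Z'\subset Z''$ and $B^\perp\otimes B'^\perp\subset B''^\perp$. Since $W''$ is the tensor product filtration, the tensor product of witnesses of levels $j$ and $j'$ is a witness of level $j+j'$. So $\fe_p$ is additive.

Finally, for all but finitely many $p$, reduction commutes with the finitely many intersections $W_j\cap Z$ and $W_j\cap B$. For these primes $\fe_p(K)=\fe_0(K)$.
\end{proof}

\section{Tangles, the cone of $z$, and the projector}\label{sec:tangle}

We work in Bar-Natan's category of dotted cobordisms for $A$ \cite{BN}. Every four-ended object is a sum of shifts of the vertical tangle $\one$ and the turnback $\tb$. We write $S$ for the saddle between them, in either direction. The dots at the four corners give central elements
\begin{align*}
x&=X_{NW}-X_{SW}=X_{NE}-X_{SE},\\
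y&=X_{NW}+X_{SE}=X_{NE}+X_{SW},\\
z&=X_{NW}-X_{NE}=X_{SW}-X_{SE};
\end{align*}
compare \cite{KWZ}. Here $x$ vanishes on $\one$, $z$ vanishes on $\tb$, $S^2=y$, and $xy=yz=zx=0$. Under stacking, $x$ is additive, while $z$ is the same for each factor and for the product.

\subsection{Replacing twist regions}
A knot passes twice through a four-ended subtangle $J$. Let $\xi_J$ be the sum of the $\xi_j$ along the first passage. The sum along the second passage is $-\xi_J$. Let $2w_J$ be the sum of $\xi_i\xi_j$ over all $i<j$ that lie on the same passage. By \eqref{eq:arc},
\begin{equation}\label{eq:ab}
[d,\xi_J]=a_J,\qquad [d,w_J]=b_J\xi_J,
\end{equation}
where $a_J=\hat X_{1,\rm in}-\hat X_{1,\rm out}$ and $b_J=\hat X_{1,\rm out}-\hat X_{2,\rm in}$. Suppose that disjoint subtangles $J$ contain all the crossings. Expanding the definition of $e$ gives
\begin{equation}\label{eq:interlace}
e=\sum_Jw_J+\sum_{J\prec J'}\xi_J\xi_{J'},
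\end{equation}
where $J\prec J'$ means that the passages occur in the order $J,J',J,J'$. The same formula computes $w$ of a tangle from its subtangles.

\begin{lemma}\label{lem:replace}
Let $J$ be a twist region. Replace its complex by any homotopy equivalent one, and replace $\xi_J,w_J$ by any operators on the new complex that satisfy \eqref{eq:ab}. Then the induced equivalence of knot complexes commutes with the operators \eqref{eq:interlace} up to $A$-linear homotopy.
\end{lemma}

\begin{proof}
Let $\varphi$ be the equivalence and let $\xi',w'$ be the new operators. The complex of a braid is invertible, so its endomorphism complex has cohomology only in degree $0$. Hence $\xi'\varphi-\varphi\xi_J=[d,h]$ for some $h$. Then $w'\varphi-\varphi w_J-b_Jh$ is closed, so it equals $[d,h']$ for some $h'$.

The terms of \eqref{eq:interlace} that involve $J$ are $w_J+\xi_J\sigma$, where $\sigma$ is the sum of the $\pm\xi_{J'}$ met between the two passages through $J$. We have $[d,\sigma]=b_J$. Therefore $e'\varphi-\varphi e=[d,h'+h\sigma]$.
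\end{proof}

\subsection{A model for $K_m$}
Put the basepoint at the top left end of the stack, and travel down the left strand and up the right strand. All four ends of each block $T(a,b)$ then have $\hat X$ equal to the unsigned dot. So the operators of each block satisfy
\begin{equation}\label{eq:block}
[d,\xi]=x,\qquad [d,w]=z\xi .
\end{equation}
No two blocks are related by $\prec$, so $\xi$ and $w$ add under stacking.

We start with $T=T(4,-3)$. For its left and right columns we use the standard twist complexes (see \cite{CK})
\[
L_0\xrightarrow{S}L_1\xrightarrow{x}L_2\xrightarrow{y}L_3\xrightarrow{x}L_4,\qquad
R_3\xrightarrow{y}R_2\xrightarrow{x}R_1\xrightarrow{S}R_0 .
\]
Here $L_0=R_0=\one$, all other terms are $\tb$, $L_i$ has degree $i$, and $R_j$ has degree $-j$. The letters $x,y$ refer to the corners of the column. Following the strands, we find $L\prec R$, $(a_L,b_L)=(x,y)$ and $(a_R,b_R)=(y,-x)$. The equations \eqref{eq:ab} are solved by
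\begin{align*}
\xi_L&: L_4\xrightarrow{1}L_3,\ \ L_2\xrightarrow{1}L_1, &
w_L&: L_4\xrightarrow{1}L_2,\ \ L_3\xrightarrow{1}L_1,\ \ L_2\xrightarrow{2S}L_0,\\
\xi_R&: R_0\xrightarrow{S}R_1,\ \ R_2\xrightarrow{1}R_3, &
w_R&: R_0\xrightarrow{S}R_2,\ \ R_1\xrightarrow{1}R_3 .
\end{align*}
From now on $T$ denotes the resulting complex, with
\begin{equation}\label{eq:T}
\xi_T=\xi_L,\qquad w_T=w_L+w_R+\xi_L\xi_R .
\end{equation}
The signs in \eqref{eq:T} are forced by \eqref{eq:block}. Indeed, $y_L-y_R=z$ and
\[
[d,s_1w_L+s_2w_R+s_3\xi_L\xi_R]=(s_1y_L-s_3y_R)\xi_L+(s_3-s_2)x\xi_R,
\]
and none of $y\xi_L$, $z\xi_L$, $x\xi_R$ is zero.

For $T'=T(-3,4)$ we use the reflection of this model in the vertical axis. The reflection fixes $x,y$ and negates $z$. Since the signs are forced, $\xi_{T'}$ is the reflection of $\xi_T$, while $w_{T'}$ is the reflection of $-w_T$. For $T(3,-4)$ we use the dual complex $T'^\vee$, with transposed column operators. Again the signs are forced. Under the adjunction $\Hom(\one,-\cdot T'^\vee)\cong\Hom(T',-)$, its operators become minus the graded precomposition with $\xi_{T'}$ and $w_{T'}$. We put
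\[
M_m=T^m(T'^\vee)^m .
\]

Let $\sD(M)=\Hom(\one,M)$ and $\sN(M)=\Hom(\one,\tb M)$ be the complexes of the two crossingless closures of $M$. Let $\ep$ be an odd variable of degree $-1$ and weight $1$, with $d\ep=z$. Adjoining $\ep$ forms the cone of $z$. With the standard twist complex for the clasp, the clasp closure of $M$ has the complex
\[
\sC(M)=\big(\ep\,\sN(M)\xrightarrow{\ S\ }\ep\,\sD(M)\xrightarrow{\ z\ }\sD(M)\big),
\]
whose terms are placed in degrees $-2,-1,0$. For the clasp we have $(a,b)=(z,-x)$, and $x$ vanishes on $\sD(M)$. So we may take $\xi=\ep$ and $w=0$ there. Lemma \ref{lem:replace}, applied to one region at a time, now gives
\begin{equation}\label{eq:model}
C(K_m)\simeq\sC(M_m),\qquad e=w_{M_m}-\ep\,\xi_{M_m}.
\end{equation}

\subsection{The projector}
The Cooper--Krushkal projector \cite{CK} is
\[
P=\big(\cdots\xrightarrow{-x}\tb\xrightarrow{\ y\ }\tb\xrightarrow{-x}\tb\xrightarrow{\ S\ }\one\big).
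\]
We call its term of degree $-n$ \emph{position $n$}. The complexes $P\tb$ and $\tb P$ are contractible. Let $\iota:\one\to P$ be the inclusion. Define three operators on $P$, whose components are identities except for a saddle out of position $0$:
\[
u:n\mapsto n+2,\qquad \eta:2k\mapsto2k+1,\qquad -\xi_P:2k-1\mapsto2k .
\]
The first is the periodicity map of \cite{Hog1}. They satisfy
\begin{equation}\label{eq:P}
\begin{gathered}
[d,u]=[\xi_P,u]=0,\qquad [d,\eta]=y,\qquad [d,\xi_P]=x,\\
[\xi_P,\eta]=-u,\qquad \xi_P^2=zu=z\xi_P=0 .
\end{gathered}
\end{equation}
In particular $P$ satisfies \eqref{eq:block} with $w_P=0$.

For any complex $M$ with operators satisfying \eqref{eq:block}, put $e_M=w_M-\ep\xi_M$. Then $[d,e_M]=\ep x$ is central. Hence
\[
e(\varphi)=e_M\varphi-\varphi e_{M'}
\]
is a chain map on $\Hom(M',M)[\ep]$. It is a derivation for both composition and stacking. We define
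\[
\sP(M)=\Hom(\one,PM)[\ep],\qquad \sH(M)=H(\sP(M)).
\]
The top of $P$ is joined to the bottom of $M$ in this closure. So, with $x,y$ now denoting the elements of $M$,
\[
\sP(M)=\big(\cdots\xrightarrow{\ y\ }\sN(M)\xrightarrow{\ x\ }\sN(M)\xrightarrow{\ S\ }\sD(M)\big)[\ep].
\]
We have $\sN(\tb)=\kk[x,y]/(xy)$, $\sD(\one)=\kk[y,z]/(yz)$, and $\sD(\tb)=\sN(\one)=\kk[y]$. It follows that
\begin{equation}\label{eq:H1}
\sH(\tb)=0,\qquad \sH(\one)=\cR:=\kk[u,\zeta]/(\zeta^2),\quad\text{where } \zeta=\ep u .
\end{equation}
By \eqref{eq:P}, $\cR$ is a subalgebra of $\End(P)[\ep]$ on which both $d$ and $e$ vanish. Thus $\sH(M)$ is an $\cR[e]$-module.

Note that $\sC(M)$ is a subcomplex of $\sP(M)$. It consists of position $0$ together with the $\ep$-part of position $1$. The operator $\ep\xi_P$ vanishes on it, so the inclusion commutes with $e$.

\section{Computation for the tangle $T(4,-3)$}\label{sec:block}

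Let $\delta$ be the sum of degree and weight. The differential raises $\delta$ by one, while $u$, $\ep$, $\xi$ and $e$ preserve it.

\begin{prop}\label{prop:block}
The module $\sH(T)$ lies in a single $\delta$-grading, and
\[
\sH(T)=\cR\,g\oplus(\cR/u^2)\,a\oplus(\cR/u^2)\,b,\qquad eg=a,\quad ea=-2ua,\quad eb=-ub .
\]
The module $\sH(T')$ has the same description, with $eg=a$, $ea=2ua$ and $eb=ub$.
\end{prop}

\begin{proof}
The state $(L_i,R_j)$ is $\tb$ if $i,j\geq1$. It is $\one$ if exactly one of $i,j$ is zero, and it is $\one$ with an extra circle if $i=j=0$. Let $[i,j]_n$ be the element of this state in position $n$ with all circles labelled $1$. For Koszul signs we order the factors as $\ep,L,R,P$. For $i,j,n\geq1$ we have
\[
d[i,j]_n=\lambda_i[i+1,j]_n+(-1)^i\rho_j[i,j-1]_n+(-1)^{i+j}\rho_n[i,j]_{n-1},
\]
where $(\lambda_1,\dots,\lambda_4)=(x,y,x,0)$ and $(\rho_1,\rho_2,\rho_3,\dots)=(1,x,y,x,y,\dots)$. Let $X_l,X_r,X_\circ$ be the dots on the left strand, the right strand and the extra circle of the state $(0,0)$. We also need
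\begin{align*}
d[0,0]_{2k}&=[1,0]_{2k}, & d[0,1]_0&=[1,1]_0+(X_r+X_\circ)[0,0]_0,\\
d[0,2]_0&=[1,2]_0, & d[0,2]_1&=y[1,2]_1+y[0,2]_0,\\
d[2,0]_0&=(y+z)[3,0]_0, & d[0,3]_0&=[1,3]_0+(y-z)[0,2]_0,\\
d[3,0]_1&=-y[3,0]_0 .
\end{align*}
Recall that $d(\ep c)=zc-\ep\,dc$, and that $z$ vanishes in positions $n\geq1$.

\emph{Generators.} The elements
\[
g=[4,0]_0,\qquad b=[3,0]_0,\qquad q=[2,0]_0+[3,0]_1-\ep[3,0]_0
\]
are cycles. Consider the subcomplex of $\sP(T)$ formed by all states except $(0,2)$ and $(0,3)$, and filter it by the degree of the state. By \eqref{eq:H1}, the turnback states contribute nothing to the first page. The sequence of states $(0,1)\to(0,0)\to(1,0)$ is split exact. So the homology of this subcomplex is free over $\cR$ on $q,b,g$. Similarly, the homology of the quotient complex is free on
\[
[0,2]_0\qquad\text{and}\qquad[0,3]_0-[0,2]_1+\ep[0,2]_0 .
\]

\emph{Relations.} Lift these two classes to the chains
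\begin{align*}
p_2={}&[0,2]_0+[0,0]_2+[1,2]_1-[2,2]_2+[1,1]_2-[3,2]_3+[4,2]_4-[3,1]_4,\\
p_3={}&[0,3]_0-[0,2]_1+\ep p_2-[1,3]_1-[2,3]_2+[3,3]_3+[2,2]_3\\
&+[2,1]_4+[4,3]_4-[3,1]_5-[4,2]_5-2[4,1]_6 .
\end{align*}
Put $a=q-2ug$. The formulas above give
\begin{align*}
dp_2&=[3,0]_4=u^2b,\\
dp_3&=[2,0]_4+[3,0]_5-\ep[3,0]_4-2[4,0]_6=u^2a .
\end{align*}
So the connecting map is injective, and $\sH(T)$ has the stated presentation.

\emph{The operator.} Here $e=w_L+w_R+\xi_L\xi_R-\ep(\xi_L+\xi_P)$. Put
\[
\beta=[3,2]_1-[4,2]_2+[3,1]_2,\qquad\text{so that}\qquad d\beta=-[3,2]_0-[3,0]_2 .
\]
Then
\begin{align*}
eg&=[2,0]_0+[4,2]_0+[3,1]_0-\ep[3,0]_0\\
&=a+d\big([4,2]_1+[3,1]_1+2[4,1]_2\big),\\
eb&=[1,0]_0+[3,2]_0=-ub+d\big([0,0]_0-\beta\big).
\end{align*}
Using $\xi_P[3,0]_1=[3,0]_2$ and $X_l-X_r=z$, we also get
\begin{align*}
eq={}&2(X_l+X_\circ)[0,0]_0+[2,2]_0+[1,1]_0+[1,0]_1+y[3,2]_1\\
&-\ep\big(2[1,0]_0+[3,2]_0+[3,0]_2\big)\\
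={}&d\big(2[0,1]_0+[2,2]_1-[1,1]_1+2\ep[0,0]_0-\ep\beta\big).
\end{align*}
Hence $ea=-2ua$ in homology. Since $a=eg$ and $b=\xi_Lg$, the three generators have the same $\delta$-grading.

For $T'$, apply the reflection together with $\ep\mapsto-\ep$. This fixes $P$, $u$ and $\xi_P$, and it carries $e$ to $-e$. Replacing $a$ by $-a$ gives the last assertion.
\end{proof}

We shift the gradings of $T$ and $T'$ so that $g$ has degree and weight zero. The shifts are equal, so they cancel in $M_m$.

\section{Products of tangles and the values of $\fe_p$}\label{sec:product}

Fix $m$, and let $p$ be zero or a prime with $p\geq2m+1$. We take $\kk=\Q$ or $\kk=\Z_{(p)}$ accordingly. In either case the integers $1,\dots,2m$ are units. Write $\sH=\sH(M_m)$.

\subsection{Stacking as a tensor product}
Let $F$ be the two-term free resolution of $\sH(T)$ over $\cR$ given by Proposition \ref{prop:block}. Extend $e$ to $F$ by letting it act on the two relation generators by the same scalars as on $a$ and $b$. Define $F'$ from $\sH(T')$ in the same way.

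\begin{lemma}\label{lem:formal}
There is an isomorphism of bigraded $\cR[e]$-modules
\[
\sH\cong H\big(\Hom_\cR(F'^{\otimes m},F^{\otimes m})\big),
\]
where $e$ acts on the right side as a derivation.
\end{lemma}

\begin{proof}
Let $M,M'$ be bounded complexes. The cone of $\iota\otimes1:M'\to PM'$ is a bounded above complex of turnbacks, and $\Hom(\tb,PM)$ is contractible. So precomposition with $\iota$ is a quasi-isomorphism
\begin{equation}\label{eq:iota}
\Hom(PM',PM)[\ep]\to\Hom(M',PM)[\ep].
\end{equation}
It commutes with $e$ because $\xi_P\iota=0$.

Put $\cM(M)=\Hom(P,PM)[\ep]$. This is a dg bimodule over $\cR$, with a commuting operator $e$ and with homology $\sH(M)$. The left and right actions agree on homology, by the usual argument for idempotents \cite{Hog2}, which we recall. By \eqref{eq:iota}, the two equivalences $\iota\otimes1,1\otimes\iota:P\to PP$ are homotopic. For $r\in\cR$ and $N\simeq PN$, the endomorphism $(\iota\otimes1_N)^{-1}(r\otimes1_N)(\iota\otimes1_N)$ is natural in $N$ up to homotopy. It is $r$ for $N=P$, and hence $r\otimes1$ for $N=PM$.

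Composition gives maps that commute with $e$,
\begin{align*}
\cM(M)\otimes^{\mathbf L}_\cR\cM(M')&\to\cM(MM'),\\
\Hom(PM',PM)[\ep]&\to\mathbf R\!\Hom_\cR(\cM(M'),\cM(M)).
\end{align*}
Here we use resolutions that are semifree over the relevant algebra with $e$ adjoined. For $M'=\one$ these maps are quasi-isomorphisms, since $\cR\to\cM(\one)$ is one by \eqref{eq:H1}. For $M'=\tb$ both sides are acyclic. Hence they are quasi-isomorphisms for all bounded $M'$.

Finally, $\cR$ and $e$ preserve $\delta$, and the homology of $\cM(T)$ lies in $\delta=0$. Truncation with respect to $\delta$ therefore gives $\cM(T)\simeq\sH(T)\simeq F$ as bimodules with operator. Likewise $\cM(T')\simeq F'$. The lemma follows from the adjunction $\sP(M_m)\cong\Hom(T'^m,PT^m)[\ep]$.
\end{proof}

Without the operator, each of $F^{\otimes m}$ and $F'^{\otimes m}$ is the sum of one copy of $\cR$ and shifts of $\Cone(u^2)$. So $\sH\cong\cR\oplus\sH_{\rm tor}$, where the $u$-torsion submodule $\sH_{\rm tor}$ is free of finite rank over $\kk$.

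\begin{prop}\label{prop:G}
The graded $\kk[e]$-module $\sH$ has a direct summand $G$ with a complement that contains $\zeta\sH$. The summand has a basis $f,\phi,\phi',u\phi,u\phi'$ in degrees $0,0,-2,-2,-4$, and
\begin{equation}\label{eq:G}
\begin{gathered}
ef=u\phi,\qquad e\phi=\phi'-(2m+1)u\phi,\\
e\phi'=-(2m+1)u\phi',\qquad e(u\phi)=u\phi',\qquad e(u\phi')=0 .
\end{gathered}
\end{equation}
Moreover $\sH=\cR f\oplus\sH_{\rm tor}$, and the projection of any element of $\sH_{\rm tor}$ to $G$ has $f$-coefficient zero.
\end{prop}

\begin{proof}
The complexes $F,F'$ and their operators are induced from $\kk[u]$. Keep only the summands that involve $g$ and $a$. Since $m!$ is a unit, their $m$-th symmetric powers are summands of the tensor powers. These symmetric powers are two-term resolutions of $\kk[u]$-modules $Y$ and $Y'$. Both modules have generators $g_i=g^{m-i}a^i$ for $0\le i\le m$, with relations $u^2g_i=0$ for $i\geq1$. Put
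\[
Eg_i=(m-i)g_{i+1},\qquad Dg_i=ig_i .
\]
Then $e=E-2uD$ on $Y$ and $e=E+2uD$ on $Y'$. By Lemma \ref{lem:formal}, $\Hom_{\kk[u]}(Y',Y)$ is a $\kk[u,e]$-summand of $\sH$, with a complement that contains $\zeta\sH$.

Let $I$ and $I_+$ be the $\kk$-spans of $g_0,\dots,g_m$ and of $g_1,\dots,g_m$. Put $U=\Hom_\kk(I,I_+)$. Then
\[
\Hom_{\kk[u]}(Y',Y)=\kk[u]\,\id\oplus U[u]/u^2,\qquad e(\id)=-4uD .
\]
Define $\Gamma g_i=ig_{i-1}$ on $I$, and $\Gamma g_i=(i-1)g_{i-1}$ on $I_+$. We have $[E,\Gamma]=2D-m$ on $I$ and $[E,\Gamma]=2D-m-1$ on $I_+$. So $I$ and $I_+$ are the $\mathfrak{sl}_2$-modules of highest weights $m$ and $m-1$. Modulo $u^2$,
\begin{align*}
E+2uD&=(1-u\Gamma)(E+mu)(1+u\Gamma)&&\text{on } I,\\
E-2uD&=(1+u\Gamma)(E-(m+1)u)(1-u\Gamma)&&\text{on } I_+ .
\end{align*}
So there is a change of basis of $U[u]/u^2$, equal to the identity modulo $u$, after which
\[
e=E-(2m+1)u .
\]
Here $E$ acts on $U$ by the commutator. The change of basis does not affect the element $uD$.

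By the Clebsch--Gordan rule, $U=U_1\oplus\dots\oplus U_m$, where $U_j$ has rank $2j$. This decomposition holds over $\kk$, because the Casimir eigenvalues $(2j)^2$ have unit differences. On $U_j$, the operator $E$ is an isomorphism between consecutive $\mathfrak{sl}_2$-weight spaces, because $i(2j-i)$ is a unit for $0<i<2j$.

The element $D\in U$ has $\mathfrak{sl}_2$-weight $-1$, which is the lowest weight only for $U_1$. So $D=D_1+E\psi$ for some $\psi\in U$, with $D_1$ in the lowest weight space of $U_1$. Taking traces in $\End(I)$ gives $\operatorname{tr}D_1=m(m+1)/2$. This is a unit, so $D_1$ generates that weight space. Put
\[
f=\id+4u\psi,\qquad\phi=-4D_1,\qquad\phi'=E\phi .
\]
Then \eqref{eq:G} holds. An $e$-stable complement to $G$ in $\Hom_{\kk[u]}(Y',Y)$ is $u\kk[u]f\oplus\bigoplus_{j\geq2}U_j[u]/u^2$. The last assertions hold because $f$ generates $\sH/\sH_{\rm tor}$ and the projection to $\Hom_{\kk[u]}(Y',Y)$ is $u$-linear.
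\end{proof}

\subsection{Comparison with reduced Khovanov homology}
Write $C=\sC(M_m)$ and $\rKh=H(C/X)$. Let $Z_\kk=H(C)/XH(C)\subset\rKh$, and let $B_\kk\subset Z_\kk$ be the image of the $X$-torsion.

\begin{prop}\label{prop:compare}
The $\kk$-modules $\rKh$, $\rKh/Z_\kk$ and $Z_\kk/B_\kk$ are free. There are graded $\kk[e]$-linear maps
\[
G\longrightarrow Z_\kk\subset\rKh\xrightarrow{\ \pi\ }G
\]
whose composite is the identity. An element of $Z_\kk$ lies in $B_\kk$ if and only if its image under $\pi$ has $f$-coefficient zero.
\end{prop}

\begin{proof}
\emph{Step 1: the projection.} On $\sP(M_m)$ the basepoint dot is $X=(x+y+z)/2$. By \eqref{eq:P}, it equals $[d,k]$ for $k=(\eta-\xi_P+\ep)/2$, and $[e,k]=\zeta/2$. In particular $X$ acts by zero on $\sH$. For $c\in C$ with $dc=Xc'$, set
\[
\theta[c]=[c-kc']\in\sH .
\]
This defines a map $\theta:\rKh\to\sH$. On $Z_\kk$ it is induced by the inclusion $C\subset\sP(M_m)$, so it commutes with $e$ there. On the whole of $\rKh$ it commutes with $e$ modulo $\zeta\sH$. Composing $\theta$ with the projection to $G$ gives a $\kk[e]$-linear map $\pi$.

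\emph{Step 2: the quotient complex.} Let $\sQ(M)=\sP(M)/\sC(M)$. It is made of copies of $\sN(M)$. For $M=\one$ and for $M=M_m$, the closure $\sN(M)$ is the complex of an unknot. It is thus equivalent to $A$, with $x$ acting as $0$ and $y$ as $2X$. Filtering by position, we see that $H(\sQ(M))$ is zero in degrees $\geq0$, is $A$ in degree $-1$, and is $A/X$ in each lower degree. Two consequences follow. The map $H^0(C)\to\sH^0$ is onto. Also, $\sH(M)\cong H(\sQ(M))$ in very negative degrees, because $\sC(M)$ is bounded.

\emph{Step 3: the structure of $H(C)$.} Choose a homogeneous class $v\in H^0(C)$ that maps to $f$. The quotient of $C$ by $\sD(M_m)[\ep]$ has homology only in degree $-2$. So $v$ is represented by a cycle in $\Hom(\one,M_m)[\ep]$, and composition with this cycle gives a map
\[
\big(\sC(\one)\to\sP(\one)\to\sQ(\one)\big)\longrightarrow\big(C\to\sP(M_m)\to\sQ(M_m)\big)
\]
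of short exact sequences. In the middle it induces the inclusion $\cR f\subset\sH$, which is bijective in very negative degrees. On the right it induces multiplication by $\nu(v)\in A$. Here $\nu:C\to\sN(M_m)\simeq A$ is the chain map given by the saddle on $\sD(M_m)$ and by zero on the $\ep$-terms. Since $\nu(v)$ is homogeneous, Step 2 shows that it is a unit.

It follows that the map on the right is a quasi-isomorphism, so the other two maps have equivalent cones. As $H(\sC(\one))=A$, we obtain
\[
H(C)=Av\oplus\ker\nu,\qquad\ker\nu\xrightarrow{\ \cong\ }\sH/\cR f .
\]
Thus $\ker\nu$ is free over $\kk$ and is killed by $X$. Hence $B_\kk=\ker\nu$, $Z_\kk=\kk v\oplus B_\kk$, and $\rKh/Z_\kk\cong\ker\nu$. This proves freeness. It also shows that $\theta$ is injective on $Z_\kk$ and maps $Z_\kk^0$ onto $\sH^0$. By \eqref{eq:G}, $G$ is generated over $\kk[e]$ in degree $0$, so it lifts to $Z_\kk$.

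\emph{Step 4: the subspace $B_\kk$.} Let $v'\in\ker\nu$ have degree $0$. Then composition with $v'$ induces zero on $H(\sQ)$. So $u^j\theta(v')=0$ for large $j$, and $\pi(v')$ has $f$-coefficient zero by Proposition \ref{prop:G}. In other degrees the $f$-coefficient vanishes automatically. Since $\pi(v)=f$, the last assertion follows.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:values}]
By \eqref{eq:model} and Proposition \ref{prop:compare}, the spaces $V_p,Z_p,B_p$ of $K_m$ are the reductions of $\rKh,Z_\kk,B_\kk$. Put $c=2m+1$. From \eqref{eq:G},
\[
e^2f=u\phi',\qquad e^2\phi=-2c\,u\phi',\qquad e(\phi+2cf)=\phi'+c\,u\phi .
\]
So $G\otimes\Q$ has two Jordan blocks. One has length three and starts at $f$. The other has length two and starts at $\phi+2cf$. In degree $0$ of $G\otimes\Q$, this means that $W_0=0$, that $W_1$ is spanned by $\phi+2cf$, and that $W_2$ is everything.

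Let $\ell_f,\ell_\phi:\rKh\to\kk$ be $\pi$ followed by the coefficients of $f$ and $\phi$. Both maps in Proposition \ref{prop:compare} preserve $W_\bullet$. Hence $\ell_f$ vanishes on $B$ and on $W_0$, and $\ell_f-2c\,\ell_\phi$ vanishes on $W_1$.

If $p\neq c$, then $2c$ is a unit, and $(\phi+2cf,\ \ell_f)$ is a witness of level $1$. If $p=c$, then $\ell_f\equiv\ell_f-2c\,\ell_\phi$ modulo $p$. So $\ell_f$ vanishes on both $B_p$ and $(W_1)_p$, and $(f,\ell_f)$ is a witness of level $2$. Lemma \ref{lem:witness} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:hom}, we have a homomorphism
\[
\Phi=(\fe_p-\fe_0)_p:\cC\longrightarrow\bigoplus_{p\text{ odd prime}}\Z .
\]
By Theorem \ref{thm:values}, $\Phi(K_{(p-1)/2})$ has coordinate $1$ at $p$ and coordinate $0$ at every larger prime. These vectors form a unitriangular system, so they are a basis of the target. Thus the knots $K_{(p-1)/2}$ are a basis of a subgroup that $\Phi$ maps isomorphically onto its target, and $\ker\Phi$ is a complement. The remaining properties of these knots were established in the introduction.
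\end{proof}

\begin{thebibliography}{DHST21}

\bibitem[BN05]{BN} D.~Bar-Natan, \emph{Khovanov's homology for tangles and cobordisms}, Geom. Topol. \textbf{9} (2005).

\bibitem[CK12]{CK} B.~Cooper and V.~Krushkal, \emph{Categorification of the Jones--Wenzl projectors}, Quantum Topol. \textbf{3} (2012).

\bibitem[DHST21]{DHST} I.~Dai, J.~Hom, M.~Stoffregen and L.~Truong, \emph{More concordance homomorphisms from knot Floer homology}, Geom. Topol. \textbf{25} (2021).

\bibitem[Del80]{Del} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem[FQ90]{FQ} M.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[GHM24]{GHM} E.~Gorsky, M.~Hogancamp and A.~Mellit, \emph{Tautological classes and symmetry in Khovanov--Rozansky homology}, Duke Math. J. \textbf{173} (2024).

\bibitem[GP26]{GP} M.~Golla and J.~Pinz\'on-Caicedo, preprint on the concordance order of the Conway knot (2026), cited here as reported in \cite{San2}.

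\bibitem[Hog17]{Hog2} M.~Hogancamp, \emph{Idempotents in triangulated monoidal categories}, preprint (2017).

\bibitem[Hog19]{Hog1} M.~Hogancamp, \emph{A polynomial action on colored $\mathfrak{sl}_2$ link homology}, Quantum Topol. \textbf{10} (2019).

\bibitem[Kea89]{Kea} C.~Kearton, \emph{Mutation of knots}, Proc. Amer. Math. Soc. \textbf{105} (1989).

\bibitem[KP18]{KP} M.~H.~Kim and K.~Park, \emph{An infinite-rank summand of knots with trivial Alexander polynomial}, J. Symplectic Geom. \textbf{16} (2018).

\bibitem[KT57]{KT} S.~Kinoshita and H.~Terasaka, \emph{On unions of knots}, Osaka Math. J. \textbf{9} (1957).

\bibitem[Kir97]{Kirby} R.~Kirby (ed.), \emph{Problems in low-dimensional topology}, in Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997.

\bibitem[KL01]{KL} P.~Kirk and C.~Livingston, \emph{Concordance and mutation}, Geom. Topol. \textbf{5} (2001).

\bibitem[KWZ19]{KWZ} A.~Kotelskiy, L.~Watson and C.~Zibrowius, \emph{Immersed curves in Khovanov homology}, arXiv:1910.14584.

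\bibitem[Lam00]{Lamm} C.~Lamm, \emph{Symmetric unions and ribbon knots}, Osaka J. Math. \textbf{37} (2000).

\bibitem[Lee05]{Lee} E.~S.~Lee, \emph{An endomorphism of the Khovanov invariant}, Adv. Math. \textbf{197} (2005).

\bibitem[OSS17]{OSS} P.~Ozsv\'ath, A.~Stipsicz and Z.~Szab\'o, \emph{Concordance homomorphisms from knot Floer homology}, Adv. Math. \textbf{315} (2017).

\bibitem[Pic20]{Pic} L.~Piccirillo, \emph{The Conway knot is not slice}, Ann. of Math. \textbf{191} (2020).

\bibitem[Ras10]{Ras} J.~Rasmussen, \emph{Khovanov homology and the slice genus}, Invent. Math. \textbf{182} (2010).

\bibitem[San26a]{San1} T.~Sano, \emph{A $y$-ification of Khovanov homology}, preprint (2026).

\bibitem[San26b]{San2} T.~Sano, \emph{$y$-ified Khovanov homology, Koszul duality, and knot concordance}, arXiv:2612.02249.

\end{thebibliography}

\end{document}
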